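\documentclass[twoside,12pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\DD}{\mathbb{D}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
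\newcommand{\ov}{\overline}
\newcommand{\vf}{\mathrm{vf}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}

\begin{document}
\title[Hodge loci and analytic cycles]{Hodge loci and analytic cycles on quotients of period domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be an arithmetic quotient of a non-classical period domain of even weight with non-zero Hodge numbers. We prove that every irreducible closed analytic subvariety of $X$ whose codimension is small, in an explicit range linear in the Hodge numbers, is a component of a locus of Hodge classes. Nothing is assumed about its monodromy or its behaviour at infinity. In this range the Fourier coefficients of Garcia's theta series therefore account for the classes of all analytic subvarieties. In weight two we also describe the subvarieties of finite volume of every dimension: each is assembled from a homogeneous factor, a horizontal part, and a part no larger than a compact cycle of the domain.
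\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper asks which analytic cycles exist on a quotient of a period domain. Garcia \cite{Garcia} showed that the Hodge loci on such a quotient are the Fourier coefficients of Siegel modular forms, as Kudla and Millson \cite{KM} had shown for special cycles on locally symmetric spaces. On a Shimura variety the special cycles are rare among all subvarieties. We will see that on a non-classical quotient, in small codimension, there are no other subvarieties at all. The proof has two independent parts. An exact form that is non-negative on a subvariety of finite volume forces strong conditions on its tangent spaces, and an estimate at the cusps shows that finite volume is automatic. Here are the precise statements.

\subsection{Cycles of small codimension}
Let $(V,Q)$ be a rational quadratic space of dimension $m$. Let $\DD$ be a connected component of the domain of Hodge structures on $V$ of even weight $w\geq2$, polarized by $Q$, with given Hodge numbers. We assume that $h^{w,0},\ldots,h^{0,w}$ are all non-zero, and we put
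\[
h^0=h^{w/2,w/2},\qquad f=\rk\cF^{w/2+1}=(m-h^0)/2.
\]
Let $G=SO(V_\R)^0$, let $L\subset V$ be an even lattice, and assume that the group $\Gamma_L$ of elements of $G$ that preserve $L$ and act trivially on $L^\vee/L$ is neat. Set $X_L=\Gamma_L\backslash\DD$. Volumes are measured with a $G$-invariant hermitian metric.

For a positive definite subspace $U\subset V$ of dimension $r$, let $\DD_U\subset\DD$ be the locus where $U$ consists of Hodge classes. Its image in $X_L$ is an irreducible closed analytic subvariety of codimension $rf$. These images are the components of the Hodge loci of \cite{Garcia}.

\begin{theorem}\label{thm:main}
Assume that $f\geq2$. Put $N=4$ if $w=2$ and $N=12$ if $w>2$. Let $Z\subset X_L$ be an irreducible closed analytic subvariety of codimension $c\geq1$, where
\[
2c<h^0\qquad\text{and}\qquad Nc<m-2.
\]
Then $c=rf$ for an integer $r$, and $Z$ is the image of $\DD_U$ for a positive definite rational subspace $U\subset V$ of dimension $r$. If $Z$ has finite volume, the second inequality is not needed.
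\end{theorem}

The condition $f\geq 2$ excludes only the type $(1,n,1)$, for which $X_L$ is a Shimura variety. For example, take the Hodge numbers $(4,44,4)$ of a quintic surface. Then $X_L$ has dimension $182$, and its proper irreducible subvarieties of codimension at most $12$ are exactly the components of the Noether--Lefschetz loci of codimension $4$, $8$ and $12$.

We do not claim that the constants are optimal, but a bound linear in $m$ is unavoidable. In weight two, the locus where a fixed negative definite rational plane is a Hodge substructure has codimension $m-1-f$.

\begin{corollary}\label{cor:theta}
In the situation of Theorem \ref{thm:main}, the class $[Z]\in H^{2c}(X_L,\C)$ is a Fourier coefficient of the degree $2c$ part of a theta series of genus $r$ built from the superconnection forms of \cite{Garcia}.
\end{corollary}

\subsection{Subvarieties of any dimension in weight two}
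In weight two there are three familiar kinds of subvarieties. There are quotients of homogeneous subdomains. There are horizontal subvarieties, that is, those satisfying Griffiths transversality. Finally there are the compact cycles of $\DD$, of dimension
\[
s=\tfrac12h^{2,0}(h^{2,0}-1).
\]
Our second theorem says that, in finite volume, anything else is confined to at most $s$ dimensions.

\begin{theorem}\label{thm:product}
Let $w=2$, let $\Gamma\subset G$ be any torsion-free discrete subgroup, and let $Z\subset\Gamma\backslash\DD$ be an irreducible closed analytic subvariety of finite volume. Let $\widetilde Z\subset\DD$ be an irreducible component of its preimage. There are commuting connected reductive subgroups $G_1,G_2,G_3\subset G$, possibly trivial, and a complex orbit $\DD_1\times\DD_2\times\DD_3\subset\DD$ of $G_1G_2G_3$, such that:
\begin{enumerate}[label=(\alph*)]
\item $\widetilde Z=\DD_1\times Z'$ with $Z'\subset\DD_2\times\DD_3$;
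\item the projection $Z'\to\DD_2$ is horizontal;
\item at a general point, the image of $TZ'$ in $T\DD_3$ contains no non-zero horizontal vector. In particular $Z'\to\DD_3$ has rank at most $s$.
\end{enumerate}
If $h^{2,0}=2$ and $\dim Z\geq2$, then either $Z$ is horizontal or $\widetilde Z=\DD_1$.
\end{theorem}

We prove (a)--(c) for every flag domain whose adjoint Hodge structure has level at most two. We do not classify the possible projections to $\DD_3$.

\subsection{Relation with earlier work}
The quotients $\Gamma\backslash\DD$ go back to Griffiths and Schmid \cite{GS}. For non-classical $\DD$, Carlson and Toledo \cite{CT} proved that the compact ones are not K\"ahler, and Griffiths, Robles and Toledo \cite{GRT} proved that $X_L$ is not algebraic. Liu and Shen \cite{LS} obtained vanishing theorems which imply that the compact quotients have algebraic dimension zero. These results concern the whole quotient, and the authors of \cite{GRT} draw attention to the geometry of its subvarieties. Friedman and Laza \cite{FL} showed that a horizontal semialgebraic subvariety of $\DD$ with a large discrete stabilizer is homogeneous; we assume neither horizontality nor semialgebraicity. Theorem \ref{thm:main} is analogous to Verbitsky's theorem \cite{Verbitsky} that the subvarieties of a generic compact hyperk\"ahler manifold are trianalytic.

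The identity in \textsection\ref{ss:identity} starts from Demailly's proof \cite{Demailly} of the integrability of twisted holomorphic forms. We have no K\"ahler form, so we use an indefinite closed form instead. This introduces a negative term, which is exactly cancelled by a part of the curvature of the Hodge bundles. Proposition \ref{prop:liouville} is a version, along a distribution, of the argument behind the theorem of the fixed part \cite{Schmid}. Proposition \ref{prop:volume} plays the role that the Remmert--Stein theorem plays on a Baily--Borel compactification. It uses the reduction theory of Stuhler and Grayson \cite{Stuhler,Grayson}.

\subsection{Notation}
\begin{itemize}
\item Tangent vectors are of type $(1,0)$ unless they are called real.
\item $[\xi,\eta]_\vf$ : the bracket of vector fields. Other brackets are taken in a Lie algebra.
\item $d^cu=\operatorname{Im}\partial u$ for a real function $u$, so that $dd^c=i\partial\ov\partial$.
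\item $\pr_S$ : orthogonal projection onto $S$.
\end{itemize}

\section{Flag domains and tangent algebras}

We begin with the structure equations of a flag domain (\textsection\ref{ss:flag}--\textsection\ref{ss:forms}); see \cite{GS} for background. We then attach a graded Lie algebra to a general point of any subvariety (\textsection\ref{ss:tangent}).

\subsection{The Hodge connection}\label{ss:flag}
Until the end of \textsection\ref{sec:product}, $G$ may be any connected linear semisimple real Lie group. Let $\fg$ be its complexified Lie algebra and $B$ a positive multiple of the Killing form. A flag domain $\DD$ is a $G$-conjugacy class of Lie algebra gradings $\fg=\oplus_j\fg^j$ such that $\ov{\fg^j}=\fg^{-j}$ and
\[
\langle x,y\rangle=(-1)^{j+1}B(x,\ov y)
\]
is positive definite on $\fg^j$. It is open in the flag variety of filtrations $F^j=\fg^{\geq j}$. We write $E\in\fg^0$ for the grading element and $\fn=\fg^{<0}$. Let $\Gamma\subset G$ be discrete and torsion-free, and put $X=\Gamma\backslash\DD$.

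A finite-dimensional complex representation $M$ of $G$ gives a flat bundle $(M,\nabla)$ on $X$. It has a Hodge metric, for which the adjoint of $x\in\fg^j$ is $(-1)^{j+1}\ov x$. Splitting the Maurer--Cartan form by degrees gives
\[
\nabla=D+\theta+\ov\theta .
\]
Here $D$ is unitary, $DE=0$, and $\theta$ identifies $TX$ with $\fn\cong\fg/F^0$. On $\fg^j\cong F^j/F^{j+1}$ the connection $D$ is the Chern connection. We identify a tangent vector $\xi$ with $\theta(\xi)=\sum_{j\geq1}\xi_j$, where $\xi_j\in\fg^{-j}$. It is \emph{horizontal} if $\xi=\xi_1$. The flatness of $\nabla$ gives
\begin{align}
[\xi,\eta]_\vf&=D_\xi\eta-D_\eta\xi+[\xi,\eta],\label{eq:torsion}\\
D^2(\xi,\ov\eta)&=-\textstyle\sum_j[\xi_j,\ov{\eta_j}],\label{eq:curv}\\
D_{\ov\eta}\xi&=-\pr_\fn[\ov\eta,\xi]\quad\text{if $\xi$ is holomorphic.}\label{eq:holo}
\end{align}

\subsection{Invariant forms}\label{ss:forms}
Let $\omega_j(\xi,\ov\eta)=i\langle\xi_j,\eta_j\rangle$. If $\omega=\sum_j(-1)^{j+1}t_j\omega_j$ with $t_j\in\R$, the formula for the differential of an invariant form gives
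\begin{equation}\label{eq:domega}
\partial\omega(\xi,\eta,\ov\zeta)=-i\sum_{a,b}(t_{a+b}-t_a-t_b)\,B([\xi_a,\eta_b],\ov{\zeta_{a+b}}).
\end{equation}
In particular the form $\lambda=\omega_1-2\omega_2+3\omega_3-\cdots$ is closed.

\subsection{The tangent algebra of a subvariety}\label{ss:tangent}
Let $Z\subset X$ be an irreducible closed analytic subvariety of dimension $k$. Let $Z^\circ$ be the complement in $Z_{\mathrm{reg}}$ of a proper analytic subset, chosen so that the spaces $T^j=TZ\cap(F^{-j}/F^0)$ have constant rank on $Z^\circ$. The leading term map $\xi\mapsto\xi_j$ identifies $T^j/T^{j-1}$ with a holomorphic subbundle $\ft_j\subset\fg^{-j}$. Put
\[
\cH=\ft_1,\qquad \ft'=\oplus_{j\geq2}\ft_j,\qquad\ft=\cH\oplus\ft'.
\]
Thus $\cH$ consists of the horizontal vectors tangent to $Z$, and $\rk\ft=k$.

If $\xi$ and $\eta$ are sections of $T^a$ and $T^b$, then \eqref{eq:torsion} shows that $[\xi,\eta]_\vf$ is a section of $T^{a+b}$ with leading term $[\xi_a,\eta_b]$. Hence $\ft$ is a graded subalgebra of $\fn$. We shrink $Z^\circ$ so that
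\[
\cA=\{Y\in\cH\mid[Y,\cH]=0\}
\]
also has constant rank, and we let $\cB$ be the orthogonal complement of $\cA$ in $\cH$.

We call a subbundle \emph{parallel along $\cH$} if it is stable under $D_Y$ and $D_{\ov Y}$ for all $Y\in\cH$. We call it \emph{flat along $\cH$} if it is stable under $\nabla_Y$ and $\nabla_{\ov Y}$.

\section{Subvarieties of finite volume}

Throughout this section $Z$ has finite volume and $\cH$ has rank $p\geq1$. We derive the basic constraints on $\ft$ in \textsection\ref{ss:identity}, use them to decompose $\ft$ in \textsection\ref{ss:decomp}, and prove a Liouville property in \textsection\ref{ss:liouville}.

\subsection{A non-negative exact form}\label{ss:identity}
Let $d_j=\rk\ft_j$ and $d=k-p$. Consider the invariant forms
\[
\nu=\prod_{j\geq2}\frac{\omega_j^{d_j}}{d_j!},\qquad
\Omega=\nu\wedge\frac{\lambda^{p-1}}{(p-1)!},\qquad
dV=\nu\wedge\frac{\omega_1^p}{p!},
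\]
restricted to $Z^\circ$.

\begin{proposition}\label{prop:key}
The following hold on $Z^\circ$.
\begin{enumerate}[label=(\alph*)]
\item $[\ov\cH,\ft']\subset\ft$.
\item Each $\ft_j$ with $j\geq2$ is parallel along $\cH$.
\item $d\Omega=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a local frame of $TZ/\cH$, adapted to the filtration $T^j$, whose leading terms $n_1,\ldots,n_d$ are an orthonormal frame of $\ft'$. Let $\phi^1,\ldots,\phi^d$ be the dual forms; they vanish on $\cH$. For $j\geq 2$, the form $\omega_j$ equals $i\sum_{n_b\in\ft_j}\phi^b\wedge\ov{\phi^b}$ modulo the forms $\phi^b,\ov{\phi^b}$ belonging to levels greater than $j$. Hence $dV$ is a volume form and
\[
\nu=i^{d^2}\sigma\wedge\ov\sigma,\qquad
\sigma=\phi^1\wedge\cdots\wedge\phi^d\otimes(n_1\wedge\cdots\wedge n_d).
\]
Here $\sigma$ is the top exterior power of $TZ\to TZ/\cH$. It is a holomorphic $d$-form with values in the hermitian line bundle $\otimes_{j\geq2}\det\ft_j$. Write $D'$ for the $(1,0)$ part of the Chern connection of this line bundle and $\Theta$ for its curvature. As in \cite{Demailly}, a computation in a normal frame gives
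\begin{equation}\label{eq:demailly}
i\partial\ov\partial\nu=\Pi-i\Theta\wedge\nu,\qquad \Pi=i^{(d+1)^2}D'\sigma\wedge\ov{D'\sigma}.
\end{equation}
We multiply this by the closed form $\lambda^{p-1}/(p-1)!$ and evaluate the two terms. Let $Y_1,\ldots,Y_p$ be an orthonormal basis of $\cH$. On $Z^\circ$ we can write
\[
\lambda=\omega_1+\lambda',\qquad\lambda'=i\sum\lambda_{bb'}\phi^b\wedge\ov{\phi^{b'}},
\]
where $\lambda_{bb'}=-2\delta_{bb'}$ when $n_b,n_{b'}\in\ft_2$. Note that $\lambda'\wedge\sigma=0$.

\emph{The first term.} Differentiating $\phi^b\wedge\sigma=0$ gives $\phi^b\wedge D'\sigma=\partial\phi^b\wedge\sigma$. Therefore
\[
(\lambda')^2\wedge\Pi=0,\qquad
\lambda'\wedge\Pi=\sum\lambda_{bb'}\,\partial\phi^b\wedge\ov{\partial\phi^{b'}}\wedge\nu .
\]
Only the restrictions of the $\partial\phi^b$ to $\cH$ matter here. By \eqref{eq:torsion},
\[
\partial\phi^b(Y_a,Y_{a'})=-\langle[Y_a,Y_{a'}],n_b\rangle=-\langle Y_{a'},[\ov{Y_a},n_b]\rangle,
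\]
which vanishes unless $n_b\in\ft_2$. The coefficient $-2$ turns the sum over $a<a'$ into a sum over all pairs $(a,a')$, and we obtain
\begin{equation}\label{eq:first}
\Pi\wedge\frac{\lambda^{p-1}}{(p-1)!}
=\Pi\wedge\frac{\omega_1^{p-1}}{(p-1)!}-\sum_{a,b}|\pr_\cH[\ov{Y_a},n_b]|^2\,dV.
\end{equation}

\emph{The second term.} Write $x^\perp$ for the component of $x\in\fn$ orthogonal to $\ft$. For $Y\in\cH$, equation \eqref{eq:curv} and the curvature formula for a subbundle give
\[
-\Theta(Y,\ov Y)=\sum_b\Big(|[\ov Y,n_b]|^2-|[Y,n_b]|^2+|(D_Yn_b)^\perp|^2\Big).
\]
The operator $\operatorname{ad}Y$ preserves $\ft'$, and the adjoint of its restriction is $\pr_{\ft'}\circ\operatorname{ad}\ov Y$. Thus $\sum_b|[Y,n_b]|^2=\sum_b|\pr_{\ft'}[\ov Y,n_b]|^2$. Since $[\ov Y,n_b]\in\fn$, we get
\begin{equation}\label{eq:second}
-\Theta(Y,\ov Y)=\sum_b\Big(|\pr_\cH[\ov Y,n_b]|^2+|[\ov Y,n_b]^\perp|^2+|(D_Yn_b)^\perp|^2\Big).
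\end{equation}

When we add the two contributions, the terms involving $\pr_\cH$ cancel:
\begin{equation}\label{eq:main}
i\partial\ov\partial\Omega=\Pi\wedge\frac{\omega_1^{p-1}}{(p-1)!}
+\sum_{a,b}\Big(|[\ov{Y_a},n_b]^\perp|^2+|(D_{Y_a}n_b)^\perp|^2\Big)dV.
\end{equation}
Every term on the right is non-negative. The left side is the differential of a real invariant form, and invariant forms are bounded. By Lemma \ref{lem:stokes} every term vanishes. This proves (a). It also proves (b), because stability under $D_{\ov Y}$ is automatic for a holomorphic subbundle.

For (c), consider the hermitian pairing $i^{(d+1)^2}\alpha\wedge\ov{\alpha'}\wedge\omega_1^{p-1}$ on $(d+1,0)$-forms. It is positive semidefinite, and $D'\sigma$ is isotropic for it. So $D'\sigma$ is orthogonal to $\alpha\wedge\sigma$ for every $(1,0)$-form $\alpha$. It follows that $D'\sigma\wedge\ov\sigma\wedge\omega_1^{p-1}=0$. Since $\lambda'\wedge\ov\sigma=0$, this says that $\partial\Omega=0$. As $\Omega$ is real, $d\Omega=0$.
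\end{proof}

\subsection{Decomposition of the tangent algebra}\label{ss:decomp}
Let $\fb\subset\fg$ be the subalgebra generated by $\cB$ and $\ov\cB$, and put $\fr=\ft'\cap\fb^\perp$. We work on the dense open set where $\fb$ has maximal rank.

\begin{proposition}\label{prop:decomp}\leavevmode
\begin{enumerate}[label=(\alph*)]
\item $\cB=[\ov\cH,\ft_2]$, $[\ov\cA,\ft_2]=0$ and $[\cA,\fb]=0$.
\item $\fb^{<0}$ is generated by $\cB$, and $\ft=\cA\oplus\fb^{<0}\oplus\fr$.
\item $\cB$, $\fb$ and $\fr$ are parallel along $\cH$.
\item $\fb$ and $\fr$ are stable under $\operatorname{ad}\cH$ and $\operatorname{ad}\ov\cH$, and hence are flat along $\cH$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $x,y\in\fg^{-1}$ and $n\in\fg^{-2}$ we have
\begin{equation}\label{eq:adj}
\langle y,[\ov x,n]\rangle=\langle[x,y],n\rangle=-\langle x,[\ov y,n]\rangle .
\end{equation}
We know that $[\cH,\cH]\subset\ft_2$ and $[\ov\cH,\ft_2]\subset\cH$. So \eqref{eq:adj} gives the first two assertions of (a). Then $\cA$ commutes with $\cB$ and with $\ov\cB=[\cH,\ov{\ft_2}]$, which gives the third.

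We show next that $\cB$ is parallel along $\cH$. Let $Y\in\cH$. Both $\ov\cH$ and $\ft_2$ are stable under $D_Y$, so $\cB$ is too. We also have $D_{\ov Y}\cB\subset\cH$. Let $A$ be a section of $\cA$. Applying $D_{\ov Y}$ to $[\ov A,\ft_2]=0$ gives $[\ov{D_YA},\ft_2]=0$. By \eqref{eq:adj}, $D_YA$ is orthogonal to $\cB$. Since $D$ is unitary, $D_{\ov Y}\cB$ is orthogonal to $\cA$, and so lies in $\cB$.

For holomorphic sections $Y,Y'$ of $\cH$, the commutator of $D_Y$ and $D_{\ov{Y'}}$ is $-\operatorname{ad}[Y,\ov{Y'}]$ by \eqref{eq:curv}. Hence $[[\cB,\ov\cB],\cB]\subset\cB$. By the Jacobi identity, $\fb$ is then the sum of $[\cB,\ov\cB]$, the algebra generated by $\cB$, and the conjugate of the latter. As $\ft$ is a subalgebra, this gives (b). Part (c) now follows from Proposition \ref{prop:key}(b).

By (a), $\fb$ is stable under $\operatorname{ad}\cH$ and $\operatorname{ad}\ov\cH$. Taking adjoints, so is $\fb^\perp$. Thus $[\cH,\fr]\subset\fr$ and $[\ov\cH,\fr]\subset\ft\cap\fb^\perp$. The part of $[\ov\cH,\fr]$ of degree $-1$ lies in $\cB\cap\fb^\perp=0$, and (d) follows.
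\end{proof}

\subsection{A Liouville property}\label{ss:liouville}
By a \emph{horizontal path} we mean an integral curve in $Z^\circ$ of a real analytic local vector field $Y+\ov Y$ with $Y\in\cH$. An open subset of $Z^\circ$ is \emph{saturated} if it contains every horizontal path that it meets.

Saturated sets arise as follows. Suppose that the span of a family of real analytic sections of a flat bundle is stable under $\nabla_Y$ and $\nabla_{\ov Y}$ for $Y\in\cH$. By Taylor expansion, its fibers are constant along horizontal paths. So the open set where its rank is maximal is saturated.

\begin{proposition}\label{prop:liouville}
Let $O\subset Z^\circ$ be saturated, and let $\cE\subset M$ be a smooth subbundle over $O$ that is flat along $\cH$. Then $\cE$ is stable under the action of $\cH$ and $\ov\cH$ on $M$, and is parallel along $\cH$.
\end{proposition}

\begin{proof}
Passing to an exterior power, we may assume that $\cE$ is a line bundle. Choose a local generator $v$ on which some flat linear form equals $1$. Then $\nabla_Yv=\nabla_{\ov Y}v=0$ for $Y\in\cH$, that is, $D_Yv=-Yv$ and $D_{\ov Y}v=-\ov Yv$. Put $u=\log|v|$. Differentiating along a holomorphic section $Y$ of $\cH$ and using \eqref{eq:holo}, we find
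\begin{equation}\label{eq:levi}
\partial u(Y)=-\frac{\langle Yv,v\rangle}{|v|^2},\qquad
\partial\ov\partial u(Y,\ov Y)=\frac{|\pr_{\cE^\perp}Yv|^2+|\pr_{\cE^\perp}\ov Yv|^2}{|v|^2}.
\end{equation}
The form $\gamma=d^cu\wedge\Omega$ involves only $\partial u|_\cH$. By \eqref{eq:levi} it is independent of $v$, so it is defined on all of $O$, and it is bounded. Since $d\Omega=0$,
\begin{equation}\label{eq:dgamma}
d\gamma=\sum_a\partial\ov\partial u(Y_a,\ov{Y_a})\,dV\geq0.
\end{equation}

Extend $\gamma$ and the right side of \eqref{eq:dgamma} by zero to $Z^\circ$. The form $\gamma$ is the contraction of $dV$ with a real section of $\cH\oplus\ov\cH$. Along each horizontal path the coefficients of this section are either identically zero or smooth, with locally uniformly bounded derivatives. Fubini's theorem in flow boxes shows that \eqref{eq:dgamma} holds on $Z^\circ$ in the sense of distributions. Lemma \ref{lem:stokes} gives $d\gamma=0$, so $Yv$ and $\ov Yv$ lie in $\cE$. Then so do $D_Yv$ and $D_{\ov Y}v$.
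\end{proof}

\section{The product decomposition in level two}\label{sec:product}

We now assume that $\fg^j=0$ for $|j|>2$ and prove Theorem \ref{thm:product}, with $s=\dim\fg^{-2}$. If $\cH=0$ we take $G_1=G_2=1$ and $G_3=G$, so suppose that $\cH\neq0$. The main step (\textsection\ref{ss:constant}) is to show that an algebra which is constant along $\cH$ by construction is constant in every direction.

\subsection{The algebra generated by the horizontal directions}\label{ss:constant}
Let $\fh\subset\fg$ be generated, as a Lie algebra, by the real analytic sections of $\cH$ and $\ov\cH$ and their iterated derivatives by $D_Y$ and $D_{\ov Y}$, for $Y\in\cH$. It is parallel and flat along $\cH$. We work on the saturated open set where $\fh$ and $\fb$ have maximal rank.

Each fiber of $\fh$ is graded and stable under conjugation. It is therefore reductive, with center in degree zero. Since its generators have degree $\pm1$, it is semisimple.

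By differentiation, a subbundle that is parallel along $\cH$ and stable under $\cH$ and $\ov\cH$ is stable under $\fh$. So $\fb$ is an ideal of $\fh$, and we write $\fh=\fb\oplus\fa$ with $\fa$ the complementary ideal. Likewise $\fr$ is stable under $\fh$. But $\fr$ lies in a single degree, so the generators of $\fh$ annihilate it. Thus $\fr$ is contained in the centralizer $\fc$ of $\fh$.

\begin{lemma}\label{lem:constant}
The subalgebra $\fh$ is constant on a non-empty open subset of $\widetilde Z$.
\end{lemma}

\begin{proof}
Define $\psi:TZ\to\fr$ by $\psi(\xi)=\pr_\fr\xi_2$. Since $\cB$ is parallel along $\cH$, equation \eqref{eq:torsion} gives $\cH+[\cB,\cB]_\vf=\cH\oplus\fb^{-2}$. Comparing ranks, we find
\begin{equation}\label{eq:kernel}
\ker\psi=\cH+[\cB,\cB]_\vf=\cH\oplus\fb^{-2}.
\end{equation}

Let $\pi=\pr_\fh$, and let $\kappa=(\pi,E-\pi E)$, a section of $M=\operatorname{End}(\fg)\oplus\fg$. Both components commute with $\fh$ and are killed by $D_Y$ and $D_{\ov Y}$. So $\nabla_Y\kappa=\nabla_{\ov Y}\kappa=0$ for $Y\in\cH$. By \eqref{eq:kernel}, $\nabla_\xi\kappa=0$ whenever $\psi(\xi)=0$.

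Consider $\cE=\{\nabla_\xi\kappa\mid\xi\in TZ\}$. For holomorphic sections $\xi$ of $TZ$ and $Y$ of $\cH$ we have
\[
\nabla_Y\nabla_\xi\kappa=\nabla_{[Y,\xi]_\vf}\kappa,\qquad\nabla_{\ov Y}\nabla_\xi\kappa=0.
\]
So $\cE$ is flat along $\cH$. By Proposition \ref{prop:liouville} it is stable under $\fh$ on the open set where its rank is maximal.

Let $P:M\to\fr$ be the projection to $\fg$ followed by $\pr_\fr$. Since $\fr\subset\fc$, the map $\pr_\fr$ vanishes on $[\fh,\fg]$, and so $P$ vanishes on $\fh M$. We have $\nabla_\xi E=\xi_1+2\xi_2$. We also have $\nabla_\xi(\pi E)\in[\fh,\fg]$, because $\pi E$ is a sum of brackets of sections of $\fh$. Hence $P(\nabla_\xi\kappa)=2\psi(\xi)$, and $P$ is injective on $\cE$. It follows that $\fh\cE=0$.

In particular $\delta=\nabla_\xi\pi$ commutes with $\fh$. For a section $x$ of $\fh$ we have $\delta x=\pr_{\fh^\perp}\nabla_\xi x$. The Leibniz rule now gives, for $x,y\in\fh$,
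\[
\delta[x,y]=[\delta x,y]+[x,\delta y]=2\delta[x,y].
\]
Thus $\delta$ vanishes on $[\fh,\fh]=\fh$, which means that $\nabla_\xi\fh\subset\fh$. Conjugating, we also get $\nabla_{\ov\xi}\fh\subset\fh$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:product}}
Take a connected open subset of $\widetilde Z$ as in Lemma \ref{lem:constant}. A semisimple algebra has finitely many ideals, so $\fb$, $\fa$ and $\fc$ are constant on it. Let $G_1$, $G_2$ and $G_3$ be the corresponding connected subgroups of $G$. Their product is the identity component of the normalizer of $\fh$, so its orbits in $\DD$ are closed.

On our open set the algebra $\fg'=\fb\oplus\fa\oplus\fc$ contains $E$. So it is graded, and it contains $\nabla_\xi E=\xi_1+2\xi_2$ for $\xi\in TZ$. Hence it contains $TZ$, and the open set lies in a single orbit of $G_1G_2G_3$. This orbit is a complex submanifold. The three components of $E$ identify it with a product $\DD_1\times\DD_2\times\DD_3$, whose factors have tangent spaces $\fb^{<0}$, $\fa^{<0}$ and $\fc^{<0}$. It contains $\widetilde Z$ by irreducibility.

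By analytic continuation it is enough to check the tangential form of (a)--(c) on the open set. By \eqref{eq:kernel} we have $\fb^{<0}\subset TZ$. So $\widetilde Z$ is invariant under $G_1$, which gives (a). For $\xi\in TZ$, the vector $\xi_2\in\fb^{-2}\oplus\fr$ has no component in $\fa$, which gives (b). If the component of $\xi$ in $\fc$ is horizontal, then $\psi(\xi)=0$. By \eqref{eq:kernel} we then have $\xi\in\fh$, so that component is zero. This gives (c).

Finally let $h^{2,0}=2$ and $\dim Z\geq2$, so that $s=1$ and $\cH\neq0$. Suppose that $Z$ is not horizontal, so that $\ft_2=\fg^{-2}$. The bracket on $\fg^{-1}$ is a symplectic form. By \eqref{eq:adj}, no non-zero element of $\fg^1$ commutes with $\fg^{-2}$. Hence $\cA=0$ and $\fr=0$. Then $\ft=\fb^{<0}$ and $\widetilde Z=\DD_1$. \qed

\section{Analytic cycles on arithmetic quotients}

We return to the period domains of the introduction, of any even weight. Theorem \ref{thm:main} is the combination of Propositions \ref{prop:hodge} and \ref{prop:volume}, which are proved in \textsection\ref{ss:hodge} and \textsection\ref{ss:cusp}--\textsection\ref{ss:volume}. The application to theta series is in \textsection\ref{ss:theta}.

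Write $V^j=V^{w/2+j,w/2-j}$. We identify $\fg$ with $\wedge^2V_\C$ by $(a\wedge b)x=Q(b,x)a-Q(a,x)b$, and we take $B(x,y)=\frac12\tr(xy)$. Then $V^a\wedge V^b\subset\fg^{a+b}$, and
\begin{equation}\label{eq:wedge}
[a\wedge b,b'\wedge a']=Q(b,b')\,a\wedge a'
\end{equation}
whenever $Q(a,a')=Q(a,b')=Q(b,a')=0$.

\subsection{The case of finite volume}\label{ss:hodge}

\begin{proposition}\label{prop:hodge}
Assume that $f\geq2$. Let $Z\subset X_L$ be an irreducible closed analytic subvariety of finite volume and codimension $c$, with $2c<h^0$. Then $\widetilde Z=\DD_U$ for a positive definite rational subspace $U\subset V$.
\end{proposition}

\begin{proof}
We argue at a general point of $Z$, where $\ft$ has codimension $c$ in $\fn$.

\emph{Step 1: a large subalgebra of $\ft$.} For homogeneous $e\in V^{<0}$, the space
\[
S_e=\{v\in V^0\mid e\wedge v\in\ft\}
\]
has codimension at most $c$ in $V^0$. Since $2c<h^0$, no two spaces $S_e$, $S_{e'}$ are $Q$-orthogonal. By \eqref{eq:wedge} we get $\wedge^2V^{<0}\subset\ft$.

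Fix a non-zero $e\in V^{-1}$. The space $S_e\cap\ov{S_e}$ is non-zero, so it contains a real vector $v\neq0$. Then $e\wedge v\in\cH$. In particular $\cH\neq0$, and Proposition \ref{prop:key} applies. If $e'\in V^{<0}$ is homogeneous and $Q(\ov e,e')=0$, part (a) of that proposition gives
\[
[v\wedge\ov e,e\wedge e']=Q(\ov e,e)\,v\wedge e'\in\ft.
\]
Hence $v\wedge V^{<0}\subset\ft$.

Put $V_1=\C v\oplus\bigoplus_{j\neq0}V^j$. We claim that $V_1^a\wedge V_1^{-j}\subset\ft$ for all $j>a\geq0$. We have just proved this for $a=0$. If it holds for $a$, then $V_1^{a+1}\wedge V_1^{-a}\subset\ov\cH$. For $j\geq a+2$, bracketing this space with $V_1^a\wedge V_1^{-j}\subset\ft'$ gives $V_1^{a+1}\wedge V_1^{-j}\subset\ft$. This proves the claim. So the algebra $\fs=\wedge^2V_1$ satisfies $\fs^{<0}\subset\ft$.

\emph{Step 2: determination of $\ft$.} The algebra $\fs\cong\mathfrak{so}(2f+1)$ is simple. As the Hodge numbers are non-zero, its simple roots have degree $0$ or $1$. So $\fs^{<0}$ is generated by $\fs^{-1}$, and its center is its lowest graded piece. That piece has degree at most $-2$, because $f\geq2$. By \eqref{eq:adj} we conclude that $\fs^{-1}=[\fs^1,\fs^{-2}]$.

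Proposition \ref{prop:decomp}(a) now gives $\fs^{-1}\subset\cB$, and hence $\fs\subset\fb$. The centralizer $\wedge^2V_1^\perp$ of $\fs$ lies in degree zero, so $\cA=0$.

The isotypic decomposition of $\fg$ under $\fs$ is $\fs\oplus(V_1\wedge V_1^\perp)\oplus\wedge^2V_1^\perp$. So $\fb$ meets the middle summand in $V_1\wedge S$, for a subspace $S=\ov S$ of $V_1^\perp$. Since $\fb$ is generated in degrees $\pm1$, we have $\fb=\wedge^2V'$ with $V'=V_1\oplus S$. The orthogonal complement of $V'$ is the complexification of a real subspace $U\subset V^0$, which is positive definite.

By Proposition \ref{prop:decomp}(d), $\fr$ is a $\fb$-submodule of $(V'\wedge U_\C)\oplus\wedge^2U_\C$. Every non-zero submodule of the latter meets $\fg^0$ non-trivially. Hence $\fr=0$ and $\ft=\fb^{<0}$.

\emph{Step 3: $U$ is constant.} The algebra $\ft$ is generated by $\cH$. By \textsection\ref{ss:tangent}, the iterated brackets of vector fields in $\cH$ therefore span $TZ$. Since $\fb$ is flat along $\cH$, it is locally constant, and so is $U$. An open subset of $\widetilde Z$ is thus contained in $\DD_U$. This is a connected manifold of dimension $\dim\fb^{<0}=\dim Z$, so $\widetilde Z=\DD_U$ and $c=f\dim U$.

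\emph{Step 4: $U$ is rational.} As $Z$ has finite volume, the stabilizer of $\widetilde Z$ in $\Gamma_L$ is a lattice in $O(U)\times O(U^\perp)$. The Lie algebra $\mathfrak m\subset\fg$ of its Zariski closure is defined over $\Q$. By the Borel density theorem, $\mathfrak m$ projects onto the simple algebra $\fb$. Since $\dim U<\dim V'$, this forces $\fb\subset\mathfrak m$, and $\fb$ is the only simple ideal of $\mathfrak m$ of its dimension. So $\fb$ is stable under $\operatorname{Aut}(\C)$. Then so is the space $U_\C$ of vectors that it annihilates.
\end{proof}

\subsection{An estimate at the cusps}\label{ss:cusp}
Write $\xi=\xi_o+\xi_e$ for the decomposition of a tangent vector into parts of odd and even degree. We use the hermitian metric
\[
\omega=\sum_{j\text{ odd}}\omega_j+t\sum_{j\text{ even}}\omega_j,
\]
with $t=4$ if $w=2$ and $t=1$ otherwise. Let $v\in\wedge^lV_\R$ represent a totally isotropic subspace of dimension $l\geq1$, and put $\beta=\log|v|$.

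\begin{lemma}\label{lem:cusp}
Suppose that $c\geq1$ and $Nc<m-2$, and put $k=\dim\DD-c$. There is a constant $\delta>0$, independent of $v$, such that
\[
d\Big(d^c\beta\wedge\frac{\omega^{k-1}}{(k-1)!}\Big)\geq\delta\,\frac{\omega^k}{k!}
\]
on every complex subspace $P\subset T\DD$ of dimension $k$.
\end{lemma}

\begin{proof}
The function $\beta$ is pulled back from the symmetric space of $G$, where it is a multiple of a Busemann function. Its gradient has length $\sqrt l$, so $|\partial\beta|=\sqrt{l/2}$. Its Hessian is $H(x,x)=2|\pr_{v^\perp}xv|^2/|v|^2$ for real $x$ of odd degree. The non-zero eigenvalues of $H$ are $1$, with multiplicity $l(m-2l)$, and $2$, with multiplicity $l(l-1)/2$. So $H$ has trace $l(m-l-1)$, and its eigenvalues are at most $b_l=\min(l,2)$.

We have $\partial\beta(\eta)=-\langle\eta_ov,v\rangle/|v|^2$. Differentiating again and using \eqref{eq:holo} gives
\[
\partial\ov\partial\beta(\eta,\ov\eta)=H(\eta_o,\ov{\eta_o})+2\operatorname{Re}\partial\beta(\pr_\fn[\eta_e,\ov{\eta_o}]).
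\]
Let $\xi\in P$ be the vector dual to $\partial\beta|_P$; its length is at most $\sqrt{l/2}$. On $P$, the left side of the asserted inequality is $\omega^k/k!$ times the trace over $P$ of the hermitian form
\[
q(\eta)=\partial\ov\partial\beta(\eta,\ov\eta)+\operatorname{Re}\big(-i\,\partial\omega(\xi,\eta,\ov\eta)\big).
\]
For homogeneous $\eta$ we have $q(\eta)=H(\eta_o,\ov{\eta_o})$, by \eqref{eq:domega}. So the trace of $q$ on all of $T\DD$ is $l(m-l-1)/2$. If $q\leq C_l$ on unit vectors, then
\begin{equation}\label{eq:trace}
\tr_Pq\geq\tfrac12l(m-l-1)-cC_l.
\end{equation}

We now find $C_l$. For our metric, the coefficient in \eqref{eq:domega} depends only on the parities of $a$ and $b$. Its absolute value is $t+2$ when both are odd, and $t$ otherwise. In a suitable unitary basis $\fg$ consists of skew-symmetric matrices. Their singular values occur in pairs, so the operator norm of $x\in\fg$ is at most $|x|$. Hence $|[x,y]|\leq2|x||y|$. When $t=1$, a unit vector $\eta$ therefore satisfies
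\begin{align*}
q(\eta)&\leq b_l+4\sqrt{l/2}\,|\eta_o||\eta_e|+8|\xi_o||\eta_o||\eta_e|+2|\xi_e|\\
&\leq b_l+(2+2\sqrt5)\sqrt{l/2}.
\end{align*}
So for $w>2$ we may take $C_l=b_l+5\sqrt l$.

When $w=2$, write $x,y\in\fg^{-1}$ as $\sum e_a\wedge x_a$ and $\sum e_a\wedge y_a$, where $(e_a)$ is a unitary basis of $V^{-1}$. Then $\langle[x,y],n\rangle=-\sum\ov{n_{ab}}\,Q(x_a,y_b)$, where $(n_{ab})$ is the skew-symmetric matrix of $n\in\fg^{-2}$. This is at most $|x||y||n|$ in absolute value. Hence
\[
q(\eta)\leq b_l|\eta_o|^2+(2+6)\sqrt{l/2}\,|\eta_o||\eta_e|.
\]
Maximizing subject to $|\eta_o|^2+4|\eta_e|^2=1$, we may take $C_l=\frac12\big(b_l+\sqrt{b_l^2+8l}\big)$.

In both cases $C_1=N/2$, $C_2<N$, $C_3<N$, and $C_l\leq Nl/4$ for $l\geq4$. On the other hand $l\leq m/2$. So $\frac12l(m-l-1)$ equals $(m-2)/2$ for $l=1$, is at least $m-3$ for $l=2,3$, and is at least $l(m-2)/4$ for $l\geq4$. Since $Nc\leq m-3$, the right side of \eqref{eq:trace} is positive for each of the finitely many values of $l$.
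\end{proof}

\subsection{Finiteness of the volume}\label{ss:volume}

\begin{proposition}\label{prop:volume}
An irreducible closed analytic subvariety $Z\subset X_L$ of codimension $c\geq1$ with $Nc<m-2$ has finite volume.
\end{proposition}

\begin{proof}
We use the canonical polygon $\beta_0,\ldots,\beta_m$ of $L$ and its slopes $\mu_1\leq\cdots\leq\mu_m$, recalled in \textsection\ref{ss:polygon}. Given $\epsilon>0$, choose a smooth concave function $g$ on $\R$ such that $g=0$ on $[0,\infty)$, $g'=1$ near $-\infty$, and $|g''|\leq\epsilon$. Put
\[
u=\sum_{j=1}^mg(\mu_j),\qquad a_l=g'(\mu_l)-g'(\mu_{l+1})\geq0\quad(1\leq l<m).
\]
We have $mg(\mu_1)\leq u\leq g(\mu_1)$. So $u:X_L\to(-\infty,0]$ is proper, and $g'(\mu_1)=1$ on some set $\{u\leq-R_0\}$. Since $\mu_m\geq0$, we have $\sum a_l=g'(\mu_1)$. Summation by parts gives $du=\sum a_l\,d\beta_l$ almost everywhere on $Z$.

Where $a_l>0$ we have $\mu_l<\mu_{l+1}$ and $\mu_l<0$. By Lemma \ref{lem:isotropic}, $\beta_l$ is then locally one of the functions of Lemma \ref{lem:cusp}. These functions have uniformly bounded first and second derivatives. So
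\[
\gamma=\sum_la_l\,d^c\beta_l\wedge\frac{\omega^{k-1}}{(k-1)!}
\]
is a locally Lipschitz form on $X_L$, each term being zero where $a_l=0$. We have $|da_l|\leq C\epsilon$ with $C$ independent of $\epsilon$. If $\epsilon$ is small, Lemma \ref{lem:cusp} gives
\[
d\gamma\geq\frac\delta2\,\frac{\omega^k}{k!}\quad\text{almost everywhere on }Z\cap\{u\leq-R_0\}.
\]
Moreover $du\wedge\gamma=du\wedge d^cu\wedge\omega^{k-1}/(k-1)!\geq0$ almost everywhere on $Z$.

For $R>R_0+1$ choose a smooth $\rho\geq0$ with compact support in $(-\infty,-R_0)$ that equals $1$ on $[-R,-R_0-1]$. We take $\rho$ non-decreasing to the left of this interval, and independent of $R$ to the right of it. Stokes' theorem on $Z$ gives
\[
\frac\delta2\int_Z\rho(u)\frac{\omega^k}{k!}\leq-\int_Z\rho'(u)\,du\wedge\gamma
\leq\int_{Z\cap\{u\geq-R_0-1\}}|\rho'(u)|\,du\wedge\gamma .
\]
The last integral is over a compact set and does not depend on $R$. Letting $R\to\infty$ proves the proposition, and with it Theorem \ref{thm:main}.
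\end{proof}

\subsection{Theta series}\label{ss:theta}
For a $\Gamma_L$-invariant Schwartz function $\varphi$ on $V(\mathbb A_f)^r$, let $\vartheta(\tau;\varphi)$ be the theta series of \cite[\textsection5.2]{Garcia}. By \cite[Theorems 5.2 and 5.4]{Garcia}, applied to a sublattice of $L$, its cohomology class is a holomorphic Siegel modular form of weight $m/2$. For positive definite $T$, the $T$-th Fourier coefficient of its part of degree $2rf$ is
\[
(-2\pi i)^{rf}\sum_x\varphi(x)\,[\Gamma_{L,x}\backslash\DD_{\langle x\rangle}].
\]
Here $x$ runs over the $\Gamma_L$-orbits in $V^r$ with Gram matrix $2T$, and $\Gamma_{L,x}$ is the stabilizer of $x$.

\begin{proof}[Proof of Corollary \ref{cor:theta}]
We isolate a single orbit by the usual strong approximation argument; compare \cite{Kudla}. Let $x$ be a basis of the space $U$ of Theorem \ref{thm:main}, with Gram matrix $2T$. The space $U^\perp$ is indefinite of dimension at least $5$, hence isotropic. So Witt's theorem holds for $\operatorname{Spin}(V)$: it acts transitively on the rational tuples, and on the finite adelic tuples, with Gram matrix $2T$.

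Choose a compact open subgroup $K\subset\operatorname{Spin}(V)(\mathbb A_f)$ such that the image $\Gamma'$ of $K\cap\operatorname{Spin}(V)(\Q)$ lies in $\Gamma_L$. By strong approximation for $\operatorname{Spin}(U^\perp)$, the rational points of $Kx$ form the single orbit $\Gamma'x$. Choose a $K$-invariant Schwartz function whose restriction to the tuples with Gram matrix $2T$ is the characteristic function of $Kx$. Let $\varphi$ be the sum of its translates by $\Gamma_L/\Gamma'$. The $T$-th coefficient above is then a non-zero multiple of $[Z]$, and we rescale $\varphi$.
\end{proof}

\appendix
\section{Stokes' theorem and reduction theory}

We record two standard tools in the form in which they were used.

\subsection{Stokes' theorem in finite volume}
The following is a variant of Gaffney's theorem \cite{Gaffney}. The notation is that of \textsection\ref{ss:tangent}.

\begin{lemma}\label{lem:stokes}
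Suppose that $Z$ has finite volume. Let $\gamma$ be a bounded measurable real $(2k-1)$-form on $Z^\circ$ whose distributional differential is locally integrable and non-negative. Then $d\gamma=0$.
\end{lemma}

\begin{proof}
By Fatou's lemma it suffices to find Lipschitz functions $0\leq\chi\leq1$, compactly supported in $Z^\circ$, that tend to $1$ pointwise and satisfy $\int_Z|d\chi|\to0$.

Since $X$ is complete, there is a compactly supported cutoff that equals $1$ on a ball of radius $R$ and has gradient at most $1/R$. It contributes at most $\vol(Z)/R$. The part of $Z\smallsetminus Z^\circ$ in its support is compact and has zero $(2k-1)$-dimensional Hausdorff measure. Cover this part by finitely many balls of radii $r_a$, with $\sum r_a^{2k-1}$ arbitrarily small. Multiply the cutoff by functions that vanish on these balls and equal $1$ outside their doubles. The volume of $Z$ in a ball of radius $r$ is $O(r^{2k})$, uniformly on compact sets. So the extra contribution is $O(\sum r_a^{2k-1})$.
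\end{proof}

\subsection{The canonical polygon}\label{ss:polygon}
A point of $\DD$ makes $V_\R$ a Euclidean space, with $|Q(x,y)|\leq|x||y|$. Consider the lower convex hull of the points $(\rk\Lambda,\log\covol\Lambda)$, where $\Lambda$ runs over the sublattices of $L$. Let $\beta_l$ be its value at $l$, and put $\mu_l=\beta_l-\beta_{l-1}$.

These are Lipschitz functions on $X_L$, since the functions $\log\covol\Lambda$ are uniformly Lipschitz on $\DD$. As $L$ is integral, $\beta_m\geq0$ and so $\mu_m\geq0$. By Mahler's criterion, $\mu_1\to-\infty$ at infinity in $X_L$.

If $\mu_l<\mu_{l+1}$, there is a unique sublattice $\Lambda_l$ of rank $l$ with $\log\covol\Lambda_l=\beta_l$; see \cite{Stuhler} and \cite[\textsection1]{Grayson}. Only finitely many sublattices have covolume below a given bound, so $\Lambda_l$ is locally constant on $\DD$.

\begin{lemma}\label{lem:isotropic}
If $\mu_l<\mu_{l+1}$ and $\mu_l<0$, then $\Lambda_l$ is totally isotropic.
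\end{lemma}

\begin{proof}
Suppose that the radical $\Lambda'$ of $Q|_{\Lambda_l}$ has rank $l'<l$. Then
\[
\log\covol(\Lambda_l/\Lambda')\leq\beta_l-\beta_{l'}<0.
\]
But $Q$ induces a non-degenerate integral form on $\Lambda_l/\Lambda'$, bounded by the quotient norm. Its discriminant is a non-zero integer of absolute value at most $\covol(\Lambda_l/\Lambda')^2<1$, which is impossible.
\end{proof}

\end{document}
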